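# Bourgain's disc algebra theorem holds for every first order elliptic system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be an elliptic system of order one on a compact manifold with boundary, of any dimension. Let $A_D$ be the uniform closure of the boundary values of its solutions. We show that $A_D$ satisfies Grothendieck's theorem and that its dual has cotype 2. Every operator from $A_D$ into a space of finite cotype extends to all continuous functions, and an operator of rank $k$ extends with a loss of $O(\log k)$. The case of the Cauchy–Riemann operator on the disc is Bourgain's theorem.

Bourgain [B1] discovered that Grothendieck's theorem remains true when $C(\mathbf T)$ is replaced by the disc algebra. His proof, those of Kislyakov [K] and the short one of Pisier [P2] all multiply analytic functions, through outer functions or square roots. This note shows that ellipticity alone is enough. In general the solutions considered here cannot be multiplied, and no subharmonicity is available for them.

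The closest earlier result in higher dimensions is Xu's theorem [X] that $L_1(\mathbf T^d)/H^1$ has cotype 2 and satisfies Grothendieck's theorem. It still concerns holomorphic functions. For subspaces defined by singular integrals, Bourgain [B2] proved interpolation theorems with respect to Lebesgue measure, whereas summing operators lead to arbitrary measures. For non-commutative Hardy spaces, see [GHXZ].

We write $\pi_q(u)$ for the $q$-summing norm of an operator $u$. Pietsch's factorisation theorem and the facts about cotype used below can be found in [P1] and [DJT].

Let $\Omega$ be a smooth compact manifold of dimension $n+1\ge 2$ with non-empty boundary $S$. Let $D$ be an $m\times m$ system of first order differential operators on $\Omega$ with smooth coefficients. We assume that $D$ is elliptic, i.e. its principal symbol is invertible at every non-zero covector. Unless otherwise indicated, function spaces are $\mathbf C^m$-valued. Let $A_D$ be the closure in $C(S)$ of
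$$\{F|_S : F\in C^\infty(\Omega),\ DF=0\}.$$
For $\bar\partial$ on the disc this is the disc algebra. For the Fueter or Dirac operator on a Euclidean ball, it is the space of quaternionic or Clifford holomorphic functions continuous on the closed ball.

**Theorem:** *There is a constant $K=K(D)$ such that the following hold for every Banach space $Y$ and every bounded operator $u:A_D\to Y$.*

*(i) If $2\le q_0<q<\infty$ and $\theta=q_0/q$, then $\pi_q(u)\le K\pi_{q_0}(u)^{\theta}\|u\|^{1-\theta}$.*

*(ii) If $2\le q<\infty$ and $u$ is $q$-summing, then $u$ extends to an operator $\hat u:C(S)\to Y$ with $\pi_q(\hat u)\le Kq\,\pi_q(u)$.*

*(iii) If $Y$ has cotype 2, for instance if $Y=\ell_1$ or $\ell_2$, then $u$ is 2-summing. If $Y$ has some finite cotype, then $u$ extends to $C(S)$.*

*(iv) If $u$ has rank $k\ge2$, it extends to $C(S)$ with norm at most $K\|u\|\log k$.*

*(v) $A_D^*$ has cotype 2, and every operator from $A_D^*$ into $\ell_2$ is 1-summing.*

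Only one property of $D$ will be used. Near $S$, up to an invertible factor, $D=\partial_\nu+B$, where $\partial_\nu$ points inwards and $B$ is tangential. By the theorem of Calderón and Seeley ([Se], see also [BLZ]), the boundary values of the smooth solutions form the space $P(C^\infty(S))$, where $P$ is a classical pseudodifferential projection of order zero. Its principal symbol $\sigma(x,\xi)$ is the spectral projection of the principal symbol of $B$ for the right half-plane. The latter symbol is odd in $\xi$, and by ellipticity it has no purely imaginary eigenvalue. Hence
$$\operatorname{Im}\sigma(x,\xi)+\operatorname{Im}\sigma(x,-\xi)=\mathbf C^m\qquad(\xi\ne0).\tag{1}$$
We prove the Theorem for the uniform closure $A$ of $P(C^\infty(S))$, where $P$ is any classical projection of order zero satisfying (1) on a closed manifold $S$.

Give $S$ a Riemannian metric for which each component has diameter at most 1, and put $d(x,y)=1$ for points in different components. We count $S$ itself as a ball of radius 2. Let
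$$\Pi=I-P^*,\qquad X=\Pi(C^\infty(S)),\qquad X_s=\Pi(L_s)\quad(1<s<\infty).$$
Then $X_s$ is the annihilator of $A$ in $L_s$, and $X$ is dense in it. Let $M$ be the uncentred maximal operator. For $p>0$ and a ball $Q$, put
$$M_pf=(M|f|^p)^{1/p},\qquad [f]_Q=\sup_{Q'\supset Q}\Big(\frac1{|Q'|}\int_{Q'}|f|^p\Big)^{1/p}\le\inf_QM_pf,$$
the supremum being over balls. Let $N=2n+2$. A *bump* on a ball $Q$ of radius $r\le2$ is a smooth scalar function $\phi$ supported in $Q$, with $|\Delta^k\phi|\le r^{-n-2k}$ for $0\le k\le N$. The letters $C,c$ denote positive constants depending only on $S$ and $P$.

Our first statement replaces the subharmonicity of $|F|^p$ used by Stein and Weiss [SW]. Conditions of the type (1) go back to Janson [J], whose convexity argument for martingales is the model for our proof. For convolution operators on $\mathbf R^n$, estimates of this kind were obtained by Uchiyama [U] by a different method.

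**Proposition 1:** *There is a $p$ with $n/(n+1)\le p<1$ such that, for every $s>1$, every $f\in X_s$ and every bump $\phi$ on a ball $Q$,*
$$\Big|\int f\phi\,\Big|\le C[f]_Q .$$

By density we may assume $0\ne f\in X$. Until $p$ is chosen, it ranges over $[1/2,1)$ and no constant depends on it. Put $H_t=e^{t^2\Delta}$ and $U(y,t)=H_tf(y)$. We use the usual Gaussian bounds for the heat kernel and its derivatives, together with Taylor's formula
$$f=\sum_{k<N}\frac{(-r^2\Delta)^k}{k!}H_rf+\frac2{(N-1)!}\int_0^r(-t^2\Delta)^NH_tf\,\frac{dt}t.\tag{2}$$

For each $r=2^{-k}$, $k\ge1$, choose a maximal $r$-separated subset of $S$. To each of its points $x$ attach the *cell* $W=\overline B(x,r)\times[r,2r]$. Add one top cell $S\times[1,\infty)$, with $r=1$ and an arbitrary centre. The cells cover $S\times(0,\infty)$ with bounded overlap. For two cells, let
$$R=\max(r,r',d(x,x')),\qquad \rho(W,W')=(R/r)^{1/4}(R/r')^{n+1}.$$
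Since $R(W,W'')\le2R(W,W')R(W',W'')/r'$, we have
$$\rho(W,W'')\le2^{n+2}\rho(W,W')\rho(W',W'').\tag{3}$$
Let $b(W)=\sup_W|U|$. Let $o(W)$ be the diameter of $U(W)$, except that $o=2b$ on the top cell. Define
$$E(W)=o(W)^2b(W)^{p-2},\qquad E^*(W)=\sup_{W'}\frac{E(W')}{\rho(W,W')},$$
with $E=0$ if $b=0$. Finally, define $\omega=\omega(W)>0$ by
$$\omega^2(b(W)+\omega)^{p-2}=E^*(W).$$

The number $\omega$ controls the oscillation of $U$ as seen from $W$. Precisely, for $\zeta\in U(W)$, $y\in S$ and $0<t\le1$, with $R=\max(r,t,d(x,y))$,
$$|U(y,t)-\zeta|\le C\omega\,(R/r)^{3/4}(R/t)^{3n+3},\qquad b(W)\le C\omega\,r^{-3/4}.\tag{4}$$

To see this, let $W'$ contain $(y,t)$ and put $\rho=\rho(W,W')$. Join $W$ to $W'$ by going up to the height $R(W,W')$, across, and down. This gives a chain of $L\le C(1+\log\rho)$ cells, each meeting the next, and all satisfying $\rho(W,\cdot)\le C\rho$. Let $\lambda\omega$ be the largest value of $o$ on the chain, attained at $W''$. If $\lambda>1$, then $b(W'')\le L\lambda(b(W)+\omega)$, so
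$$L^{p-2}\lambda^pE^*(W)\le E(W'')\le C\rho E^*(W).$$
In all cases, therefore, $L\lambda\le CL^5\rho^2\le C\rho^3$. As $|U(y,t)-\zeta|\le L\lambda\omega$, the first estimate follows. If $W'$ is the top cell, then $b(W)\le2L\lambda\omega$, which gives the second.

Call $W$ *good* if $E^*(W)\le2^{n+3}E(W)$. By (3), a cell which realises the supremum defining $E^*(W)$ up to a factor 2 is good. Thus, for every $W$,
$$E^*(W)\le2\sum_{W'\ {\rm good}}E(W')/\rho(W,W').\tag{5}$$
Also, $o\ge c\,\omega$ on a good cell. Indeed, if $o\le\omega$, then $3b\ge b+o\ge(o/\omega)(b+\omega)$, and so $E\le9(o/\omega)^pE^*$.

Let $(y,t)$ lie in a cell $W$ other than the top one. Regard $U(\cdot,t)$ as a random vector $Z$ for the probability measure $g\mapsto H_tg(y)$. Its mean is $z=U(y,\sqrt2\,t)$, and (4) gives
$$\mathbf E|Z-z|^2\le C\omega^2,\qquad \big||z|-b\big|\le C\omega.\tag{6}$$
Condition (1) enters only through the following statement.

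**Sublemma:** *There is an $r_1\in(0,1)$, independent of $f$ and $p$, such that on every good cell with $r\le r_1$,*
$$\mathbf E|Z|-|z|\ge c\,\omega^2/(b+\omega).$$

**Proof:** Otherwise there are $f_j\in X$, exponents $p_j$, good cells $W_j$ and points $(y_j,t_j)\in W_j$ with
$$\omega_j=1,\qquad t_j\to0,\qquad (b_j+1)(\mathbf E|Z_j|-|z_j|)\to0.$$
Write $z_j=|z_j|e_j$ with $|e_j|=1$. We may assume that $y_j\to y_\infty$ and $e_j\to e$. We use the rescaled coordinates $\eta\mapsto\exp_{y_j}(t_j\eta)$, with convergent orthonormal frames.

Say that $\phi_j\in C^\infty(S)$ *tends to* $\phi\in\mathcal S(\mathbf R^n)$ if $t_j^n\phi_j\to\phi$ locally uniformly in these coordinates and
$$|\nabla^k\phi_j|\le C_{k,l}\,t_j^{-n-k}(1+d(\cdot,y_j)/t_j)^{-l}\qquad\text{for all }k,l.$$
Apply (2) to $f_j-z_j$ with $r=t_j$. By (4), and since $2N>3n+3$, the pairing $\langle f_j-z_j,\phi_j\rangle$ is bounded in terms of finitely many of the $C_{k,l}$. After passing to a subsequence, there is therefore a tempered distribution $v$ such that $\langle f_j-z_j,\phi_j\rangle\to\langle v,\phi\rangle$ whenever $\phi_j$ tends to $\phi$.

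The rescaled heat kernels tend to the Euclidean ones. Hence the rescaled functions $U_j-z_j$ converge locally uniformly to $V(\eta,\tau)=e^{\tau^2\Delta}v(\eta)$. Since $o(W_j)\ge c$, the function $V$ is not constant.

Let $Z_j^\perp$ be the component of $Z_j$ orthogonal to $e_j$ in the real space $\mathbf R^{2m}$. Then
$$\mathbf E|Z_j|-|z_j|=\mathbf E\big(|Z_j|-\operatorname{Re}\langle Z_j,e_j\rangle\big)\ge\mathbf E\frac{|Z_j^\perp|^2}{2|Z_j|}\ge\frac c{b_j+1}\,\mathbf E\frac{|Z_j^\perp|^2}{1+|Z_j-z_j|}.$$
So $V(\cdot,1)$ takes its values in $\mathbf Re$, the real multiples of $e$. As $e^\Delta$ is injective on tempered distributions, $v=ge$ with $g$ real.

Now let $\hat\phi\in C_c^\infty(\mathbf R^n\setminus\{0\})$, and let $\phi_j$ be $t_j^{-n}\phi(\eta)$ times a smooth cut-off of fixed size around $y_j$. By the symbolic calculus, $P\phi_j$ tends to the function with Fourier transform $\sigma(y_\infty,\xi)\hat\phi(\xi)$. We have $\langle f_j,P\phi_j\rangle=0$. Moreover $\langle z_j,P\phi_j\rangle=\langle P^*z_j,\phi_j\rangle\to0$, because all moments of $\phi$ vanish and $|z_j|\le Ct_j^{-3/4}$. Consequently
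$$\hat g\cdot\sigma(y_\infty,\xi)^*e=0\qquad\text{on }\{\xi\ne0\}.$$
Since $g$ is real, the support of $\hat g$ is symmetric. If it contained a point $\xi\ne0$, the vector $e$ would be orthogonal to the ranges of both $\sigma(y_\infty,\pm\xi)$, contrary to (1). Hence $v$, and therefore $V$, is a polynomial. But (4) gives $|V(\eta,\tau)|\le C\tau^{3/4}$ for $\tau\ge\max(1,|\eta|)$. So $V$ is constant, a contradiction. q.e.d.

**Proof of Proposition 1:** Put $\delta(y,t)=\mathbf E|Z|^p-|z|^p$, and let $\mathcal G$ be the set of good cells with $r\le r_1$. We first show that, for $p$ close to 1 and $t<1$,
$$\delta\ge c\sum_{W\in\mathcal G}E(W)1_W-C(1-p)^{1/4}\sum_WE^*(W)1_W.\tag{7}$$

On a given cell, normalise $f$ so that $b+\omega=1$; then $E^*=\omega^2$. Let $\alpha=\mathbf E|Z|$. By (6), $\alpha\le C$, so $\alpha^p-|z|^p\ge c(\alpha-|z|)$. This is non-negative, and it is at least $c\,\omega^2$ if $W\in\mathcal G$.

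Next, the inequality $a^p\ge1+p(a-1)-(1-p)(a-1)^2$, valid for $a\ge0$, together with (6) gives
$$\alpha^p-\mathbf E|Z|^p\le\min\big(\alpha^p,\ C(1-p)\alpha^{p-2}\omega^2\big).$$
If $\omega$ is below a suitable constant, then $\alpha\ge1/2$ by (6), and we use the second bound. Otherwise we take the geometric mean of the two bounds, with exponents $1-p/2$ and $p/2$. In both cases the result is at most $C(1-p)^{1/4}\omega^2$. Since the cells have bounded overlap, (7) follows.

For $x_0\in S$ and $\tau\le1$, put $t_k=2^{-k/2}\tau$. Telescoping gives
$$H_\tau|f|^p(x_0)-|U(x_0,\tau)|^p=\sum_{k\ge1}e^{(\tau^2-t_{k-1}^2)\Delta}\delta(\cdot,t_k)(x_0)=\int\delta\,d\nu_{x_0,\tau},\tag{8}$$
where $\nu_{x_0,\tau}$ is the positive measure, carried by the levels $t=t_k$, defined by the middle expression. Fix $x_0$ and $\tau_0\le1$, and set
$$\nu=\sum_{i\ge0,\ 2^i\tau_0\le1}2^{-i/8}\nu_{x_0,2^i\tau_0}+\tau_0^{1/8}\int_S\nu_{y,1}\,dy,$$
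$$\mu(W)=\tau_0^{1/8}\,r^n\,T^{-n-1/8},\qquad T=T(W)=\tau_0+r+d(x,x_0).$$

The mass $\nu_{x_0,\tau}(W)$ is at most $C(r/\tau)^ne^{-cd(x,x_0)^2/\tau^2}$, and it vanishes if $r>\tau$. Hence $\nu(W)\le C\mu(W)$. Conversely, $\nu(W)\ge c\mu(W)$ for all cells but the top one. For this, use the term with $4T\le2^i\tau_0<8T$ if $T\le1/8$, and the last term otherwise.

We also have
$$\sum_W\mu(W)/\rho(W,W')\le C\mu(W').\tag{9}$$
Indeed, fix a dyadic $R\ge r'$, put $T'=T(W')$, and sum $(r/R)^{1/4}r^nT^{-n-1/8}$ over the cells with $R\le R(W,W')<2R$. If $T'\ge8R$, then $T\ge T'/2$, and the sum is at most $CR^nT'^{-n-1/8}$. If $T'<8R$, the cells of a given size $r$ contribute at most $C(r/R)^{1/4}r^{-1/8}$. The sum is then at most $CR^{-1/8}\le CR^nT'^{-n-1/8}$. Multiplying by $(r'/R)^{n+1}$ and summing over $R$ proves (9).

By (5) and (9),
$$\sum_W\mu(W)E^*(W)\le C\sum_{W\ {\rm good}}\mu(W)E(W).$$
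The right side is finite, since $E\le4o^p=O(r^p)$ for smooth $f$. The cells with $r>r_1$ contribute at most $C\tau_0^{1/8}\|U(\cdot,r_1)\|_\infty^p$ to it.

Now fix $p\ge n/(n+1)$ so close to 1 that, when (7) is integrated against $\nu$, its first term absorbs the contribution of $\mathcal G$ to the second. By (8), we obtain
$$|U(x_0,\tau_0)|^p\le C[f]^p_{B(x_0,\tau_0)}+C\tau_0^{1/8}\|U(\cdot,r_1)\|_\infty^p.$$
Take first for $\tau_0\le r_1$ a small constant. Since $\|U(\cdot,r_1)\|_\infty\le\|U(\cdot,\tau_0)\|_\infty$, we find $\|U(\cdot,r_1)\|^p_\infty\le C\int|f|^p$. Hence $|U(y,t)|\le C[f]_{B(y,t)}$ for all $y$ and all $t\le1$.

If $Q$ has radius $r$, $y\in Q$ and $t\le\min(r,1)$, this gives $|U(y,t)|\le C(r/t)^{2n}[f]_Q$. It remains to pair (2), with $\min(r,1)$ in place of $r$, with the bump $\phi$. q.e.d.

From now on $p$ is fixed. We call a weight $w$ *regular* if it is lower semicontinuous, bounded above and away from zero, and $M_pw\le C_0w$. Here $C_0=(2\|M\|)^{1/p}$, the norm being taken on $L_{1/p}$. Every continuous $w_0>0$ has a regular majorant $w$ with $\int w\le C\int w_0$. It is given by Rubio de Francia's series
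$$w^p=\sum_{k\ge0}(2\|M\|)^{-k}M^k(w_0^p).$$
By Chebyshev's inequality and doubling, a regular weight satisfies, for every ball $Q$,
$$w\le C\inf_{200Q}w\qquad\text{on at least half of }Q.\tag{10}$$

Let $1<s\le2$ and $v=w^{1-s}$. Since $w^p$ belongs to Muckenhoupt's class $A_1$, the weight $v$ belongs to $A_{1+(s-1)/p}\subset A_{s/p}$. The weighted vector valued maximal inequality (see [GR]; it holds on any doubling space) therefore gives
$$\Big\|\sum_iM_pg_i\Big\|_{L_s(v)}\le C\Big\|\sum_i|g_i|\Big\|_{L_s(v)},\tag{11}$$
with $C$ independent of $s$ and $w$.

We shall twice use the following variant of the classical atomic decomposition (cf. [St], Chapter III). Let $\psi$ be a positive lower semicontinuous function, bounded above and away from zero. Put $O_j=\{\psi>2^j\}$, and let $j_0$ be the largest $j$ with $O_j=S$. At level $j_0$, take the single ball $Q=S$ and $\chi_S=1$.

At each level $j>j_0$, take a Whitney covering of $O_j$ by balls $Q$, whose radius $r_Q$ is one hundredth of the distance from the centre to $S\setminus O_j$. The balls $8Q$ lie in $O_j$ and have bounded overlap. Take a subordinate partition of unity $(\chi_Q)$ on $O_j$, with $|\nabla^k\chi_Q|\le C_kr_Q^{-k}$ and $\int\chi_Q\ge c|Q|$.

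Below, $j$ always denotes the level of $Q$. Note that $\inf_{200Q}\psi\le2^{j+1}$. If a ball $Q'$ of level $j+1$ meets $Q$, then $r_{Q'}\le2r_Q$ and $Q'\subset4Q$. Thus each $Q'$ meets a bounded number of balls $Q$, and
$$\phi_{QQ'}=\chi_Q\chi_{Q'}\Big/\int\chi_{Q'}$$
is a bounded multiple of a bump on $Q'$.

Given a function $f$ and vectors $\gamma_{QQ'}$ indexed by these pairs, put
$$g_Q=f\chi_Q1_{S\setminus O_{j+1}}+\sum_{Q'}\gamma_{QQ'}\chi_{Q'},\qquad a_Q=g_Q-\chi_Q\frac{\int g_Q}{\int\chi_Q},\tag{12}$$
except that $a_S=g_S$. We claim that
$$f=\sum_Qa_Q\qquad\text{if }\ \gamma_{QQ'}=\int f\phi_{QQ'}\ \text{ for all pairs}.\tag{13}$$
Indeed, in that case $\int g_Q=\int f\chi_Q$. Let $m_j$ be the sum of $\chi_Q\int f\chi_Q/\int\chi_Q$ over level $j>j_0$, and let $m_{j_0}=0$. The $a_Q$ of level $j$ add up to $f1_{O_j\setminus O_{j+1}}+m_{j+1}-m_j$, and there are finitely many levels.

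Each $a_Q$ is supported in $4Q$, and it has mean zero unless $Q=S$. Let $\alpha_Q$ be the average of $|a_Q|$ over $4Q$. Since $\Pi$ is a Calderón–Zygmund operator and $1/p\le1+1/n$,
$$|\Pi a_Q|\le C\alpha_QM_p1_{4Q}\qquad\text{off }8Q.\tag{14}$$
Hence, by (11), for any subfamily of the balls,
$$\Big\|\Pi\sum a_Q\Big\|_{L_s(v)}\le C\Big\|\sum a_Q^\sharp\Big\|_{L_s(v)},\qquad\text{where }a_Q^\sharp=(|\Pi a_Q|+\alpha_Q)1_{8Q}.\tag{15}$$

The next result plays the role of the estimate for the $K$-functional in [P2].

**Proposition 2:** *Let $w$ be regular, $1<s\le2$ and $v=w^{1-s}$. If $f\in X_s$ and $f=f_0+f_1$ with $f_0,f_1\in L_s$, then $f=f_0'+f_1'$ with $f_0',f_1'\in X_s$ and*
$$\|f_0'\|_1+\|f_1'\|^s_{L_s(v)}\le C\big(\|f_0\|_1+\|f_1\|^s_{L_s(v)}\big).$$

**Proof:** We may assume $0\ne f\in X$, since a small error in $X_s$ can be put into $f_1$ and $f_1'$. Use (13) with $\psi=M_pf$. By Proposition 1, $|\gamma_{QQ'}|\le C[f]_{Q'}\le C2^j$. Since $|f|\le\psi$, it follows that $|a_Q|\le C2^j$.

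Let $f_0'$ be the sum of the $\Pi a_Q$ over the balls with $\inf_{8Q}w<2^j$, and let $f_1'$ be the sum over the other balls. Then $f=\Pi f=f_0'+f_1'$. Put
$$I=\int\min(\psi,\psi^sv).$$
We have $\psi\le2(M_pf_0+M_pf_1)$, and $M_p$ is bounded on $L_1$ and on $L_s(v)$. Hence $I\le C(\|f_0\|_1+\|f_1\|_{L_s(v)}^s)$, and it suffices to bound both terms by $CI$.

By (14) and the $L_2$ boundedness of $\Pi$, we have $\|\Pi a_Q\|_1\le C2^j|Q|$. For a ball of the first kind, (10) shows that $w\le C_12^j$ on half of $Q$. Therefore
$$\|f_0'\|_1\le C\int\sum_j2^j1_{\{w/C_1\le2^j<\psi\}}\le C\int_{\{w<C_1\psi\}}\psi\le CI.$$

For the balls of the second kind, $\sum2^j1_{8Q}\le C\min(\psi,w)$. We compare $a_Q^\sharp$ with $2^j1_{8Q}$ by a duality argument familiar from weighted Hardy spaces [ST]. The $L_4$ boundedness of $\Pi$ gives $\int(a_Q^\sharp)^4\le C2^{4j}|Q|$. By (10), the supremum of $v$ on any ball is at most $C$ times its average there. So, for $h\ge0$, Hölder's inequality yields
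$$\int a_Q^\sharp hv\le C2^j\int_{8Q}\big(M^v(h^{4/3})\big)^{3/4}v,$$
where $M^v$ is the maximal operator of the doubling measure $v\,dx$. As $s'\ge2$, the map $h\mapsto(M^v(h^{4/3}))^{3/4}$ is bounded on $L_{s'}(v)$, uniformly in $s$. Summing over $Q$ and using (15), we get
$$\|f_1'\|_{L_s(v)}^s\le C\int\min(\psi,w)^sv\le CI.$$
q.e.d.

In the disc, the projection below is obtained by conjugating the Riesz projection with an outer function, an idea of Mityagin and Pełczyński (see [Pe]). We use instead Pisier's extension theorem for regular operators ([P3], Theorem 3). It states that if an operator $T$, from a closed subspace of an $L_s$-space into an $L_s$-space, satisfies
$$\big\|\max_i|Tf_i|\big\|_s\le\kappa\big\|\max_i|f_i|\big\|_s$$
for all finite families $(f_i)$, then it extends to the whole space with norm at most $\kappa$. To apply it, we view $\mathbf C^m$-valued functions as scalar functions on $m$ copies of the underlying space.

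**Proposition 3:** *If $w$ is regular and $2\le q<\infty$, there is a projection of norm at most $Cq$ from $L_q(w)$ onto the closure of $A$.*

**Proof:** Let $s=q'$ and $v=w^{1-s}$. By duality, it suffices to project $L_s(v)$ onto $X_s$ with norm at most $Cq$.

Use the decomposition with $\psi=w$. By (10), each ball $Q$ has a subset of measure at least $|Q|/2$ on which $2^j<w\le C2^j$. These subsets have bounded overlap, all levels being taken together.

For $f\in X_s$, let $Tf=(\int f\phi_{QQ'})$. We regard $Tf$ as an element of the $\ell_s$-space in which the pair $(Q,Q')$ has mass $2^{j(1-s)}|Q'|$. If $f_i\in X_s$ and $g=\max_i|f_i|$, Proposition 1 gives
$$\max_i|(Tf_i)_{QQ'}|\le C\inf_{Q'}M_pg.$$
Therefore, by (11),
$$\big\|\max_i|Tf_i|\big\|_s\le C\|M_pg\|_{L_s(v)}\le C\|g\|_{L_s(v)}.$$
Thus $T$ has an extension $\tilde T$ to $L_s(v)$ of norm at most $C$.

For an arbitrary $f\in L_s(v)$, define $a_Q$ by (12) with $\gamma=\tilde Tf$, and put $\Pi_wf=\Pi\sum_Qa_Q$. We have
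$$\|a_Q\|_s^s\le C\int_{O_j\setminus O_{j+1}}|f|^s\chi_Q+C\sum_{Q'}|\gamma_{QQ'}|^s|Q'|,$$
and hence
$$\sum_Q2^{j(1-s)}\|a_Q\|_s^s\le C\|f\|^s_{L_s(v)}.\tag{16}$$
So $\Pi_w$ is a well defined linear map into $X_s$. By (13), it is the identity on $X_s$.

The norm of $\Pi$ on $L_s$ is at most $Cq$, so $\|a_Q^\sharp\|_s\le Cq\|a_Q\|_s$. Let $G_j$ be the sum of the $a_Q^\sharp$ of level $j$. It vanishes off $\{w>2^j\}$. By Hölder's inequality,
$$\Big(\sum_jG_j\Big)^s\le\Big(\sum_{2^j<w}2^j\Big)^{s-1}\sum_j2^{j(1-s)}G_j^s\le\frac2v\sum_j2^{j(1-s)}G_j^s .$$
Combining this with (15), (16) and the bounded overlap at each level, we obtain $\|\Pi_wf\|_{L_s(v)}\le Cq\|f\|_{L_s(v)}$. q.e.d.

**Proof of the Theorem:** We first reduce Pietsch measures to regular weights. For $0<\varepsilon\le1$, let
$$J_\varepsilon=H_\varepsilon+PH_\varepsilon-H_\varepsilon P.$$
This operator has a smooth kernel $k_\varepsilon$. The $H_\varepsilon$ form a bounded family of scalar pseudodifferential operators of order 0, so their commutators with $P$ form a bounded family of order $-1$. Hence $\sup_x\int|k_\varepsilon(x,y)|\,dy\le C$. On $A$ we have $J_\varepsilon=PH_\varepsilon$. Thus $J_\varepsilon$ maps $A$ into $A$, and $J_\varepsilon F\to F$ uniformly, first for smooth $F\in A$ and then for all $F\in A$.

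Put $u_\varepsilon=uJ_\varepsilon$. This operator is always 2-summing, because $\|J_\varepsilon F\|_\infty\le C_\varepsilon\|F\|_2$. Suppose that $u$ is $q$-summing, with Pietsch measure $\lambda$ on $S$. Take a regular majorant of $\int|k_\varepsilon(x,\cdot)|\,d\lambda(x)$ plus a small constant, and normalise it. By Hölder's inequality, we obtain a regular weight $w$ with $\int w=1$ and
$$\|u_\varepsilon F\|\le C\pi_q(u)\|F\|_{L_q(w)}\qquad(F\in A).\tag{17}$$

(i) We use the simultaneous lifting argument of [P2]. Assume $0<\pi_{q_0}(u)<\infty$. Take $w$ from (17) for the exponent $q_0$, and put $s=q_0'$ and $v=w^{1-s}$. Let $y^*\in Y^*$ with $\|y^*\|\le1$.

Extend $y^*u$ to a measure and compose it with $J_\varepsilon$. This represents the functional $y^*u_\varepsilon$ by a smooth function $f_0$ with $\|f_0\|_1\le C\|u\|$. By (17), the same functional is represented by some $f_1$ with $\|f_1\|_{L_s(v)}\le C\pi_{q_0}(u)$.

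Then $f_0-f_1\in X_s$. Apply Proposition 2 to it with the weight $tw$, where $t^{1-s}\pi_{q_0}(u)^s=\|u\|$. We get $f_0-f_1=f_0'+f_1'$. The function $h=f_0-f_0'=f_1+f_1'$ still represents $y^*u_\varepsilon$, and it satisfies both
$$\|h/w\|_{L_1(w)}\le C\|u\|\qquad\text{and}\qquad\|h/w\|_{L_s(w)}\le C\pi_{q_0}(u).$$
By Hölder's inequality, $\|h/w\|_{L_{q'}(w)}\le C\pi_{q_0}(u)^\theta\|u\|^{1-\theta}$. Since $y^*$ is arbitrary,
$$\|u_\varepsilon F\|\le C\pi_{q_0}(u)^\theta\|u\|^{1-\theta}\|F\|_{L_q(w)}.$$
This bounds $\pi_q(u_\varepsilon)$, and we let $\varepsilon\to0$.

(ii) By Pietsch's theorem, $u$ factors through the inclusion of $A$ into its closure in some $L_q(\lambda)$. We may therefore assume that $Y$ is reflexive. By (17) and Proposition 3, $u_\varepsilon$ extends to $C(S)$ with $q$-summing norm at most $Cq\,\pi_q(u)$. A cluster point of these extensions in the weak operator topology, as $\varepsilon\to0$, is the required $\hat u$.

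(iii) We use Maurey's extrapolation, as in [B1] and [P2]. Take $q_0=2$ if $Y$ has cotype 2; otherwise take $q_0$ strictly larger than a cotype exponent of $Y$. By a theorem of Maurey ([DJT], Chapter 11), $\pi_{q_0}\le C_Y\pi_{2q_0}$ for all operators into $Y$. Here $C_Y$ depends only on the exponents and on the cotype constant of $Y$. By (i),
$$\pi_{q_0}(u_\varepsilon)\le C_YK\,\pi_{q_0}(u_\varepsilon)^{1/2}\|u_\varepsilon\|^{1/2}.$$
The left side is finite, so it is at most $CC_Y^2\|u\|$. The same bound then holds for $\pi_{q_0}(u)$, and (ii) gives the extension.

(iv) We have $\pi_2(u)\le\sqrt k\,\|u\|$, so $\pi_q(u)\le Kk^{1/q}\|u\|$ by (i). Apply (ii) with $q=2+\log k$, and enlarge $K$.

(v) The inequality of Proposition 2 can be summed over any finite number of copies of $S$. Hence the proofs of (i) and of the first assertion of (iii) apply, with the same constants, to all finite $\ell_\infty$-sums of copies of $A$.

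Let $x_1,\dots,x_k\in A^*$ and $E=\ell_\infty(\{-1,1\}^k;A)$. Define $T:\ell_\infty^k\to E^*=L_1(\{-1,1\}^k;A^*)$ by $Te_i=\epsilon_ix_i$, where the $\epsilon_i$ are the coordinate signs. By the contraction principle, $\|T\|\le2\mathbf E\|\sum\epsilon_ix_i\|$.

Now $T$ is the adjoint of an operator from $E$ into $\ell_1^k$, whose 2-summing norm is at most $C\|T\|$. So $T$ factors through a Hilbert space with constant $C\|T\|$, and the little Grothendieck theorem gives $\pi_2(T)\le C\|T\|$. Therefore
$$\Big(\sum\|x_i\|^2\Big)^{1/2}\le\pi_2(T)\le C\,\mathbf E\Big\|\sum\epsilon_ix_i\Big\|.$$
The last assertion is the standard dual form of the fact that all operators from $A$ into $\ell_1$ are 2-summing ([P1], Chapter 6). q.e.d.

**Final Remarks:**

1) The space $A_D$ is never a quotient of a space of continuous functions on a compact set, so the Theorem does not reduce to Grothendieck's. Paley's operator shows this, as it does in the disc [Pe].

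For an elliptic system the sum in (1) is direct, so $I-P^*$ also satisfies (1). Proposition 1 and (13) then give $|\langle F,g\rangle|\le C\|F\|_1\|g\|_{\rm bmo}$ for $F\in A_D$. In a chart, let $\phi_k(x)=\chi(x)e^{i2^kx\cdot\xi}e$, where $0\ne e\in\operatorname{Im}\sigma(x_0,\xi)$ and $\chi$ is a cut-off near $x_0$. Lacunary series with square summable coefficients belong to bmo. Hence $F\mapsto(\langle F,\phi_k\rangle)_k$ is 1-summing from $A_D$ into $\ell_2$. It is not compact, since $P\phi_k=\sigma(\cdot,\xi)\phi_k+O(2^{-k})$ uniformly. On a space of continuous functions, every 1-summing operator into $\ell_2$ is compact.

2) Systems acting between vector bundles are covered too. One adds a complementary bundle on $S$ and lets $P$ be the identity on it. Condition (1) also allows underdetermined constraints. For example, the Theorem holds for the uniform closure of the smooth tuples $(g_0,\dots,g_n)$ on $\mathbf T^n$ with $g_0+\sum R_jg_j=0$, where the $R_j$ are the Riesz transforms.

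3) The proof does not apply to overdetermined systems such as the Cauchy–Riemann equations in several variables, and nothing is claimed here for the ball or polydisc algebras. Nor have we treated the analogue of Pisier's result [P2] on $L_r/H^r$ for $r<1$.
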